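# The uniform structure of $L_p$ and of $\ell_p\oplus\ell_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $2<p<\infty$, every Banach space uniformly homeomorphic to $L_p$ is isomorphic to $L_p$. For every $1<p<\infty$ with $p\ne2$, the corresponding statement for $\ell_p\oplus\ell_2$ is false.

## 1. Introduction

All spaces are real, and $L_p=L_p[0,1]$. A Banach space has *unique uniform structure* if every space uniformly homeomorphic to it is linearly isomorphic to it. Uniformly homeomorphic spaces are *net equivalent*, that is, they have bi-Lipschitz equivalent nets. A net equivalence gives a *coarse Lipschitz embedding*: a map $F$ which, after multiplication by a scalar, satisfies
$$\|y-y'\|-b\le\|Fy-Fy'\|\le D\|y-y'\|+b$$
for some constants $D,b$.

**Previous results.** Let $1<p<\infty$, $p\neq2$.

- A space net equivalent to $L_p$ is isomorphic to a complemented subspace of $L_p$ (Ribe [Ri1], Heinrich–Mankiewicz [HM]). There are uncountably many non-isomorphic such subspaces [BRS].
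- $L_p$ is not uniformly homeomorphic to $\ell_p$ (Bourgain for $p<2$, Gorelik for $p>2$; see [JLS]).
- Johnson, Lindenstrauss and Schechtman [JLS] proved uniqueness for $\ell_p$, and for finite sums of $\ell_{p_i}$ with all exponents on one side of $2$.
- Kalton and Randrianarivony [KR] extended this to all finite sums with every $p_i\ne2$. They also showed that $L_p$ does not coarse Lipschitz embed into $\ell_p\oplus\ell_2$.
- Kalton [K1] proved uniqueness for certain spaces $(\sum\ell_s^n)_{\ell_p}$. See [BL] for a recent account.

Whether $L_p$ and $\ell_p\oplus\ell_2$ have unique uniform or net structure is Problem 1 in the survey of Godefroy, Lancien and Zizler [GLZ]. To my knowledge, neither question had been answered for any $p\ne2$.

**Theorem A.** *Let $2<p<\infty$. If $L_p$ coarse Lipschitz embeds into a closed subspace $X$ of $L_p$, then $X$ contains an isomorphic copy of $L_p$. Every Banach space that is net equivalent, or uniformly homeomorphic, to $L_p$ is isomorphic to $L_p$.*

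**Theorem B.** *Let $1<p_1<\dots<p_n<\infty$ with $n\ge2$ and some $p_i=2$. Then $\ell_{p_1}\oplus\dots\oplus\ell_{p_n}$ is uniformly homeomorphic to a space not isomorphic to it.*

Thus the restriction $p_i\neq 2$ in [KR] is necessary. The construction has a by-product, answering a question recalled in [HOS, §8].

**Corollary C.** *For $1<p<\infty$, $p\ne2$, some complemented subspace of $L_p$ has no unconditional basis.*

I do not settle the case of $L_p$ with $1<p<2$.

**The method.** Haydon, Odell and Schlumprecht [HOS] study $X\subset L_p$, $p>2$, through its *limiting conditional variances*: the weak limits in $L_{p/2}$ of $x_n^2$, where $(x_n)$ is weakly null in $X$. Burkholder's inequality turns these limits into subspaces of $X$. For Theorem A (§§2–4), we show that a nonlinear embedding produces enough such variances to rebuild the Haar system.

In [HOS], the subspaces with only "small" variances have a norm of the form
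$$\Big(\sum\|x_n\|_p^p\Big)^{1/p}\vee\Big(\sum\|x_n\|_2^2\Big)^{1/2}\tag{1.1}$$
over finite-dimensional blocks. For Theorem B (§§5–7), we design blocks on which the two parts of such a norm can be separated nonlinearly but not linearly. The two proofs are independent.

**Notation and quoted results.** From now on $2<p<\infty$, $r=p/2$ and $q=p/(p-1)$. We write $\gamma$ for the $L_p$-norm of a standard Gaussian. Besides textbook facts, we use the following.

1. [Bu, Ro] For martingale differences,
$$\Big\|\sum d_j\Big\|_p^p\approx\sum\|d_j\|_p^p+\Big\|\sum\mathbb E[d_j^2|\mathcal F_{j-1}]\Big\|_r^r.$$
For independent $\xi_j\ge0$, $\mathbb E(\sum\xi_j)^r\le C_r\big(\sum\mathbb E\xi_j^r+(\sum\mathbb E\xi_j)^r\big)$.
2. [JMST, Theorem 9.1] A subspace of $L_p$ isomorphic to $L_p$ contains a complemented copy of $L_p$. By the decomposition method, a complemented subspace of $L_p$ that contains $L_p$ is therefore isomorphic to $L_p$.
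3. [Ma] An operator from a subspace of a type 2 space into a Hilbert space extends to the whole space. Its norm increases by a factor depending only on the type 2 constant.
4. [Pe] Let $1<t<\infty$. An infinite $\ell_t$-sum of nonzero finite-dimensional Euclidean spaces is isomorphic to $\ell_t$. If $V$ is a finite-dimensional $C$-complemented subspace of $L_t$, then $V\oplus\ell_t$ is $C'(C,t)$-isomorphic to $\ell_t$.
5. [JO] An infinite-dimensional complemented subspace of $L_p$ that embeds in $\ell_p\oplus\ell_2$ and has an unconditional basis is isomorphic to $\ell_p$, $\ell_2$, $\ell_p\oplus\ell_2$ or Rosenthal's space $X_p$.

## 2. Variances that force a copy of $L_p$

Let $\Delta=\{0,1\}^{\mathbb N}$ with its usual measure $|\cdot|$. Let $\mathcal D_m$ be the set of cylinders of length $m$, let $\mathcal A_m$ be the algebra they generate, and put $\mathcal A=\bigcup_m\mathcal A_m$.

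For a closed subspace $X\subset L_p$, let $\mathcal C(X)\subset L_r$ be the closure of the finite sums of squares of elements of $X$. It is a weakly closed convex cone.

**Proposition 2.1.** *Let $\nu:\mathcal A\to\mathcal C(X)$ be finitely additive. Suppose that, for some $K$ and some $\alpha>\beta\geq0$,*
$$\sum_{I\in\mathcal D_m}\|\nu(I)\|_r^r\ge\alpha\quad(m\in\mathbb N),\qquad\|\nu(B)\|_r^r\le K|B|+\beta\quad(B\in\mathcal A).$$
*Then $X$ contains an isomorphic copy of $L_p$.*

*Proof.* **Step 1: a positive operator.** For $B\in\mathcal A$ put
$$\mu(B)=\lim_m\sum_{I\in\mathcal D_m,\ I\subset B}\|\nu(I)\|_r^r,\qquad\kappa(B)=\int\nu(\Delta)^{r-1}\nu(B).$$
The sums eventually decrease, since $\nu\ge0$. Both set functions are finitely additive on the clopen sets, so they extend to Borel measures. We have $\mu(\Delta)\ge\alpha$ and $\mu(B)\le K|B|+\beta$ on $\mathcal A$. Hence the atoms of $\mu$ have total mass at most $\beta$, and $\mu$ is not purely atomic.

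Extend $\nu$ linearly to an operator $T_0$ on $\mathcal A$-simple functions. Hölder's inequality gives $|T_0a|^r\le\nu(\Delta)^{r-1}T_0(|a|^r)$. Thus
$$\int a^r\,d\mu\le\|T_0a\|_r^r\le\int a^r\,d\kappa\qquad(a\ge0).$$
In particular $\mu\le\kappa$, and $T_0$ extends to $L_r(\kappa)$ with the same inequalities.

Choose a Borel set $E$ with $\mu(E)>0$, containing no atom of $\mu$, on which $d\mu/d\kappa$ is bounded away from $0$. Identify $(E,\mu/\mu(E))$ with $\Delta$ and rescale $T_0$. We obtain a positive operator $T:L_r(\Delta)\to L_r$ such that
$$Ta\in\mathcal C(X),\qquad\|a\|_r\le\|Ta\|_r\le C\|a\|_r\qquad(a\ge0).$$

For $\mathcal A$-simple $a\ge0$, let $Ma$ be the decreasing limit of $\max_{I\in\mathcal D_m}T(a1_I)$. The map $M$ is sublinear. From
$$\|a\|_r^r\le\sum_{I\in\mathcal D_m}\|T(a1_I)\|_r^r\le\int\Big(\max_{I\in\mathcal D_m}T(a1_I)\Big)^{r-1}Ta$$
and Hölder's inequality we get
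$$\|Ma\|_r\ge C^{-1/(r-1)}\|a\|_r.\tag{2.1}$$

**Step 2: limiting conditional variances.** *For each nonempty $B\in\mathcal A$ there is a weakly null sequence $(x_N)$ in $X$, with $\|x_N\|_p^p\le4\gamma^pC^r|B|$, whose squares converge weakly in $L_r$ to some $w_B$ with $M1_B\le w_B\le T1_B$.*

Given $N$, take $m$ with $B\in\mathcal A_m$ and $2^m\ge N^4$. For each $I\in\mathcal D_m$ contained in $B$, choose a finite sum $v_I=\sum_{l\in L_I}y_l^2$ with $y_l\in X$, so that $\sum_I\|v_I-T1_I\|_r\le1/N$. Let $L$ be the disjoint union of the $L_I$, and let $\mathbf y=(y_l)_{l\in L}$.

The operator $S:\mathbb R^L\to L_2$, $Su=\sum u_ly_l$, satisfies $\|S\|_{HS}^2\le C+1$. So there is an orthogonal projection $\Pi$ of rank at most $N$ such that $S'=S(1-\Pi)$ has $\|S'\|^2\le(C+1)/N$. For a standard Gaussian vector $g$, put
$$Z_N=S'g\in X,\qquad w_N=\mathbb EZ_N^2=|(1-\Pi)\mathbf y|^2\le|\mathbf y|^2=\sum_Iv_I.$$

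Let $P_I$ be the coordinate projection onto $\mathbb R^{L_I}$, and call $I$ *bad* if $\|P_I\Pi\|>1/N$. Since $\sum_I\|P_I\Pi\|^2\le N$, there are at most $N^3$ bad cylinders. Their union has measure at most $1/N$, so $\|\sum_{I\text{ bad}}v_I\|_r\to0$. For the other cylinders, $v_I^{1/2}=|P_I\mathbf y|\le w_N^{1/2}+|\mathbf y|/N$. Therefore
$$M1_B\le w_N+\frac3N|\mathbf y|^2+\sum_{I\text{ bad}}v_I+\sum_I|v_I-T1_I|.$$
Along a subsequence, $w_N$ thus converges weakly to some $w_B$ between $M1_B$ and $T1_B$.

Let $\phi\in L_\infty$. The variable $\int Z_N\phi$ has mean $0$ and variance at most $\|S'\|^2\|\phi\|_2^2$. The variable $\int Z_N^2\phi$ has mean $\int w_N\phi$ and variance
$$2\|S'^*\phi S'\|_{HS}^2\le2\|\phi\|_\infty^2\|S'\|^2\|S\|_{HS}^2.$$
Both variances tend to $0$. Also $\mathbb E\|Z_N\|_p^p=\gamma^p\|w_N\|_r^r\le2\gamma^pC^r|B|$ for large $N$. Apply the Markov and Chebyshev inequalities, with $\phi$ running through the indicators of dyadic intervals. A diagonal choice gives realizations $x_N$ of $Z_N$ with the required properties.

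**Step 3: the Haar system.** This step follows [HOS, Proposition 4.2]. Enumerate all cylinders as $I_1,I_2,\dots$, and let $\eta_j>0$ be small. Using Step 2, choose recursively increasing finite dyadic $\sigma$-algebras $\mathcal F_j$, vectors $x_j\in X$, and $d_j=\mathbb E[x_j|\mathcal F_j]-\mathbb E[x_j|\mathcal F_{j-1}]$, such that
$$\|x_j-d_j\|_p\le\eta_j,\qquad\|d_j\|_p^p\le5\gamma^pC^r|I_j|,\qquad\big\|\mathbb E[d_j^2|\mathcal F_{j-1}]-w_{I_j}\big\|_r\le\eta_j.$$
To do so, take $\mathcal F_{j-1}$ fine enough to approximate $w_{I_j}$. Then take $x_j$ far out in the sequence given by Step 2, and take $\mathcal F_j$ fine enough to approximate $x_j$.

For finitely supported $(c_j)$, let $a=\sum c_j^21_{I_j}$. Then
$$\sum|c_j|^p|I_j|\le\|a\|_r^r,\qquad Ma\le\sum c_j^2w_{I_j}\le Ta.$$
If the $\eta_j$ are small enough, Burkholder's inequality and (2.1) give $\|\sum c_jx_j\|_p\approx\|a\|_r^{1/2}$. The right side is the $L_p$-norm of the square function of $\sum c_jh_{I_j}$, where $h_I$ are the Haar functions. By Paley's inequality, $(x_j)$ is equivalent to $(h_{I_j})$, which spans a copy of $L_p$. ∎

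## 3. A lemma against loss of mass

Weak limits of squares can vanish, as they do for disjointly supported sequences. The next lemma bounds this loss.

Fix a free ultrafilter on $\mathbb N$. For $\mathbf n\in\mathbb N^k$, write $\lim_{\mathbf n}=\lim_{n_1}\cdots\lim_{n_k}$ for the iterated limit along it. Limits of functions are weak limits.

**Lemma 3.1.** *Let $(f_{\mathbf n})_{\mathbf n\in\mathbb N^k}$ be bounded in an $L_p$-space. Suppose $\|f_{\mathbf n}-f_{\mathbf n'}\|_p\le\rho$ whenever $\mathbf n,\mathbf n'$ differ in one coordinate. Then*
$$\lim_{\mathbf n}\|f_{\mathbf n}\|_p^p\le2^{p+1}k\rho^p+C(p,k)\Big\|\lim_{\mathbf n}f_{\mathbf n}^2\Big\|_r^r.$$

*Proof.* Put $u=u_{\mathbf n}=f_{\mathbf n}^2$ and $\Theta=\lim_{\mathbf n}\|u\|_r^r$. Let $v_j=\lim_{n_{j+1}}\cdots\lim_{n_k}u_{\mathbf n}$, which depends only on $n_1,\dots,n_j$. Thus $v_k=u$ and $v_0=\lim_{\mathbf n} f_{\mathbf n}^2$.

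Define $\lambda_k=1$ and $\lambda_{j-1}=\lambda_j^r/(8k)$. For each $\mathbf n$, the measure space is covered by the sets
$$E_0=\{v_0\ge\lambda_0u\},\qquad E_j=\{v_j\ge\lambda_ju,\ v_{j-1}<\lambda_{j-1}u\}\quad(1\le j\le k).$$
Clearly $\int_{E_0}u^r\le\lambda_0^{-r}\|v_0\|_r^r$.

Fix $j\ge1$. On $E_j$ we have $u\le\psi$, where
$$\psi=\lambda_j^{-1}v_j\,1_{\{v_{j-1}\le\lambda_{j-1}v_j/\lambda_j\}}$$
depends only on $n_1,\dots,n_j$. Let $\mathbf n'$ be $\mathbf n$ with $n_j$ replaced by a new variable $n'$. At each point, either $|f_{\mathbf n}|\le2|f_{\mathbf n}-f_{\mathbf n'}|$ or $u_{\mathbf n}\le4u_{\mathbf n'}$. Hence
$$\int_{E_j}u^r\le2^p\rho^p+4\int\psi^{r-1}u_{\mathbf n'}.$$
Take limits in $n_k,\dots,n_{j+1}$, and then in $n'$. The last integral becomes
$$\int\psi^{r-1}v_{j-1}\le\lambda_{j-1}\lambda_j^{-r}\|v_j\|_r^r=\frac{\|v_j\|_r^r}{8k}.$$
Now take the remaining limits and use weak lower semicontinuity of the norm. This gives $\lim_{\mathbf n}\int_{E_j}u^r\le2^p\rho^p+\Theta/(2k)$. Summing over $j$,
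$$\Theta\le\lambda_0^{-r}\|v_0\|_r^r+2^pk\rho^p+\Theta/2.\qquad∎$$

## 4. Proof of Theorem A

Suppose $L_p(\Delta)$ coarse Lipschitz embeds into $X\subset L_p$. Precompose the embedding with a Borel map into a countable set that moves points by at most $1$, and rescale. We obtain $D\geq1$ such that for *every* $\varepsilon>0$ there is a Borel map $F:L_p(\Delta)\to X$ with
$$\|y-y'\|-\varepsilon\le\|Fy-Fy'\|\le D\|y-y'\|+\varepsilon.\tag{4.1}$$
We shall choose $\delta,s\in(0,1)$, then $k\in\mathbb N$, and finally $\varepsilon\le\min(s,k^{-1/2})$. For a random element $Z$ of $L_p$, write $[Z]=(\mathbb E\|Z\|_p^p)^{1/p}$.

**Gaussian derivatives.** Let $g,g'$ be independent standard Gaussian families indexed by all pairs $(j,I)$, where $j\le k$ and $I$ is a cylinder. For $\mathbf n\in\mathbb N^k$ put
$$x_{\mathbf n}(u)=k^{-1/2}\sum_{j=1}^k\sum_{I\in\mathcal D_{n_j}}u_{j,I}1_I,\qquad\Phi_{\mathbf n}(u)=\mathbb E\,F\big(x_{\mathbf n}(u+sg')\big).$$
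At each point of $\Delta$, $x_{\mathbf n}(g)$ is a standard Gaussian. The map $\Phi_{\mathbf n}$ is a smooth $X$-valued function of finitely many variables. For $B\in\mathcal A$ define
$$A_{\mathbf n}(B)=\sum_{j=1}^k\ \sum_{I\in\mathcal D_{n_j},\ I\subset B}g'_{j,I}\,\partial_{j,I}\Phi_{\mathbf n}(g).$$

Let $G_B$ be the orthogonal projection, in the variable $g'$, onto the closed span of all $g'_{j,I}$ with $I\subset B$. Differentiating the Gaussian kernel shows that
$$A_{\mathbf n}(B)=s^{-1}G_B\,F\big(x_{\mathbf n}(g+sg')\big).$$
For a scalar function $f(g')$ we have $\|G_Bf\|_p=\gamma\|G_Bf\|_2$. Consequently $\sum_i\|G_{B_i}f\|_p^p\le\gamma^p\|f\|_p^p$ for disjoint sets $B_i$. By Fubini's theorem, the same holds for the norm $[\,\cdot\,]$.

**Two upper bounds.** Set to zero the variables $g'_{j,I}$ with $I\subset B$. This changes $x_{\mathbf n}(g+sg')$ by at most $s\gamma|B|^{1/p}$ in $[\,\cdot\,]$, and $G_B$ annihilates the resulting function. So (4.1) gives
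$$[A_{\mathbf n}(B)]\le D\gamma^2|B|^{1/p}+\gamma\varepsilon/s.\tag{4.2}$$

If $\mathbf n,\mathbf n'$ differ in one coordinate, then $(x_{\mathbf n}-x_{\mathbf n'})(g+sg')$ is pointwise Gaussian with variance at most $4/k$. Hence, for every $m$,
$$\Big(\sum_{I\in\mathcal D_m}[A_{\mathbf n}(I)-A_{\mathbf n'}(I)]^p\Big)^{1/p}\le\rho:=\frac{3D\gamma^2}{s\sqrt k}.\tag{4.3}$$

**A lower bound.** Let $m\le\min_jn_j$ and $B\in\mathcal A_m$. We use the Maurey–Pisier rotation [Pi]. Let $g^\theta$ equal $g\cos\theta+g'\sin\theta$ in the coordinates with $I\subset B$, and $g$ in the others. For each $\theta$, the derivative $\frac d{d\theta}\Phi_{\mathbf n}(g^\theta)$ has the same distribution as $A_{\mathbf n}(B)$. Also $\|\Phi_{\mathbf n}(u)-F(x_{\mathbf n}(u))\|\le D\gamma s+\varepsilon$ for all $u$. Therefore
$$\frac\pi2[A_{\mathbf n}(B)]\ge[\Phi_{\mathbf n}(g^{\pi/2})-\Phi_{\mathbf n}(g)]\ge\sqrt2\gamma|B|^{1/p}-2D\gamma s-3\varepsilon.$$
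Thus $|B|\le C_0([A_{\mathbf n}(B)]^p+s^p)$, where $C_0=C_0(p,D)$.

Next we average over $B$, as in the $X_p$ inequalities of [JMST, NS]. Let $B$ contain each $I\in\mathcal D_m$ independently with probability $\delta$. With $V_I=\mathbb E_{g'}A_{\mathbf n}(I)^2$, we have
$$[A_{\mathbf n}(B)]^p=\gamma^p\,\mathbb E_g\int\Big(\sum_{I\subset B}V_I\Big)^r.$$
Rosenthal's inequality for nonnegative variables, applied pointwise, gives
$$\mathbb E_B[A_{\mathbf n}(B)]^p\le C_r\Big(\delta\sum_{I\in\mathcal D_m}[A_{\mathbf n}(I)]^p+\delta^r[A_{\mathbf n}(\Delta)]^p\Big).$$
Since $\mathbb E|B|=\delta$, and by (4.2), there is $C_1=C_1(p,D)$ with
$$\delta\le C_1\Big(\delta\sum_{I\in\mathcal D_m}[A_{\mathbf n}(I)]^p+\delta^r+s^p\Big).$$
Choose $\delta$ with $C_1\delta^{r-1}\le1/4$, and then $s$ with $C_1s^p\le\delta/4$. We obtain
$$\sum_{I\in\mathcal D_m}[A_{\mathbf n}(I)]^p\ge\frac1{2C_1}\qquad(m\le\min_jn_j).\tag{4.4}$$
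Since $p>2$, we can now fix $k$ such that $2^{p+1}k\rho^p\le1/(4C_1)$.

**Passing to variances.** Define
$$\nu(B)=\lim_{\mathbf n}\mathbb E\,A_{\mathbf n}(B)^2\in\mathcal C(X).$$
By orthogonality of the $g'_{j,I}$, the function $B\mapsto\mathbb EA_{\mathbf n}(B)^2$ is additive on $\mathcal A_m$ once $\min_j n_j\ge m$. So $\nu$ is finitely additive.

Moreover, $\nu(B)$ is the weak limit of $A_{\mathbf n}(B)^2$ itself in $L_r(\mathbb P\times[0,1])$. Indeed, it suffices to test against functions that involve only finitely many Gaussians, and $A_{\mathbf n}(B)$ does not involve those Gaussians when $\min_j n_j$ is large.

Fix $m$. Apply Lemma 3.1 to $f_{\mathbf n}=(A_{\mathbf n}(I))_{I\in\mathcal D_m}$, with counting measure on $\mathcal D_m$. By (4.3) and (4.4),
$$\sum_{I\in\mathcal D_m}\|\nu(I)\|_r^r\ge\alpha:=\frac1{4C_1C(p,k)}.$$
The number $\alpha$ depends on neither $m$ nor $\varepsilon$. By (4.2),
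$$\|\nu(B)\|_r^r\le(2D\gamma^2)^p|B|+(2\gamma\varepsilon/s)^p.$$
Choose $\varepsilon$ with $(2\gamma\varepsilon/s)^p<\alpha$. Proposition 2.1 shows that $X$ contains $L_p$.

Finally, let $X$ be net equivalent to $L_p$. Then $X$ is isomorphic to a complemented subspace of $L_p$ ([Ri1, HM]; the ultrapower proof uses only net equivalence, see [GLZ, §3]). We have just shown that it contains $L_p$. By quoted result 2, it is isomorphic to $L_p$. ∎

## 5. Finite-dimensional blocks

A *bundle* is a finite probability space with a finite-dimensional Euclidean space attached to each point. For a section $x$, let $\|x\|_t$ be the $L_t$-norm of $\omega\mapsto|x(\omega)|$.

**Proposition 5.1.** *Let $0<\varepsilon\le1/2$. There are a bundle with space of sections $E$, a subspace $H\ne0$ of $E$ with orthogonal projection $Q$, and an operator $U$ on $E$, such that:*

- *(i) $\big\|\,|h(\cdot)|-\|h\|_2\big\|_2\le\varepsilon\|h\|_2$ for all $h\in H$;*
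- *(ii) $QU=Q$, $\|U-Q\|_{2\to2}\le\varepsilon$ and $\|U\|_{p\to p}\le2$;*
- *(iii) every linear $S:H\to E$ with $QS=I_H$ has $\|S\|_{2\to p}\ge1/\varepsilon$.*

We need two lemmas. The first is an uncertainty relation of the kind studied in [FHS, Ad]. The symbols $\mathbb E_a,\mathbb E_\sigma$ denote uniform averages. Operators on $\mathbb R^d$ act on the first factor of $\mathbb R^d\otimes K$.

**Lemma 5.2.** *Given $N,L$, there are $d$ and orthogonal projections $P_{\sigma,a}$ on $\mathbb R^d$ $(\sigma\le N,\ a\le L)$ with $\sum_aP_{\sigma,a}=I$ for each $\sigma$, such that for every Euclidean space $K$ and every unit vector $h\in\mathbb R^d\otimes K$,*
$$\sum_\sigma\mathbb E_a\big(\sqrt L\,|P_{\sigma,a}h|-1\big)^2\le100.\tag{5.1}$$

*Proof.* Take $N$ independent uniformly random orthogonal decompositions of $\mathbb R^d$ into $L$ subspaces of equal dimension. For an array $c$ with $|c_{\sigma,a}|\le2$ and $\mathbb E_ac_{\sigma,a}=0$, put
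$$T_c=\sum c_{\sigma,a}P_{\sigma,a},\qquad v(c)=\sum_\sigma\mathbb E_ac_{\sigma,a}^2.$$
Fix a unit vector $h\in\mathbb R^d$. Writing Gaussian vectors in polar coordinates and using Jensen's inequality,
$$\mathbb E\exp\big(\tfrac d8\langle T_ch,h\rangle\big)\le\prod_{\sigma,a}(1-c_{\sigma,a}/4)^{-d/(2L)}\le e^{dv(c)/32}.$$
So $|\langle T_ch,h\rangle|>v(c)/4+20$ with probability at most $2e^{-5d/2}$. The sphere has a $1/4$-net with at most $9^d$ points. Hence $\|T_c\|\le v(c)/2+40$ with probability tending to $1$ as $d\to\infty$. Using a finite net of arrays, independent of $d$, we can arrange that $\|T_c\|\le v(c)/2+50$ for all $c$.

Given a unit vector $h\in\mathbb R^d\otimes K$, put
$$u_{\sigma,a}=L|P_{\sigma,a}h|^2,\qquad c^0=\frac{u-1}{u+1},\qquad c=c^0-\mathbb E_ac^0,\qquad\Sigma=\sum_\sigma\mathbb E_a\frac{(u-1)^2}{u+1}.$$
Then $\langle T_ch,h\rangle=\Sigma$ and $v(c)\le\Sigma$, so $\Sigma\le100$. Finally, $(\sqrt u-1)^2\le(u-1)^2/(u+1)$. ∎

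Put $\kappa_L=p(p-1)\int_0^1(1-t)(1+t\sqrt L)^{p-2}\,dt$. Then $\kappa_L\ge1$ and $\kappa_L/L^{r-1}\to1$ as $L\to\infty$. Taylor's formula gives
$$x^p\le m^p+pm^{p-1}(x-m)+\kappa_L(x-m)^2\qquad(0\le m\le1,\ 0\le x\le\sqrt L).\tag{5.2}$$

**Lemma 5.3.** *Let $0<\theta<1$ and $\rho=\theta/\kappa_b$. For functions $x,y\ge0$ on $b$ equally likely points,*
$$\rho\,\mathbb Ex^p+(1-\rho)(p\,\mathbb Exy-p+1)\le(\mathbb Ex^2)^r+(1-\rho)p\,\mathbb E(y-1)+\frac r{1-\theta}\mathbb E(y-1)^2.$$

*Proof.* Consider the affine function
$$D(t)=(\mathbb Ex^2)^r-t\,\mathbb Ex^p-(1-t)(p\,\mathbb Ex-p+1).$$
Since $u^r\ge1+r(u-1)$, we have $D(0)\ge r\,\mathbb E(x-1)^2$.

If $\mathbb Ex^2=1$ and $m=\mathbb Ex$, then (5.2) gives $\mathbb Ex^p\le m^p+\kappa_b(1-m^2)\le m^p+\kappa_b(1-m^p)$. By homogeneity, every $x\geq0$ satisfies
$$\kappa_b^{-1}\mathbb Ex^p+(1-\kappa_b^{-1})(\mathbb Ex)^p\le(\mathbb Ex^2)^r.$$
Hence $D(1/\kappa_b)\ge0$, and so $D(\rho)\ge(1-\theta)r\,\mathbb E(x-1)^2$. To finish, write $xy=x+(y-1)+(x-1)(y-1)$ and use
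$$p|(x-1)(y-1)|\le(1-\theta)r(x-1)^2+\frac r{1-\theta}(y-1)^2.\qquad∎$$

*Proof of Proposition 5.1.* We build one factor in which $U$ costs $1+O(\eta)$ while a lifting costs $1+cM\eta$. We then take about $1/\eta$ tensor factors.

**Parameters.** Fix a large integer $M$, and choose the following in order.

- Choose $\theta\in(0,1)$ and an integer $b$ such that $\rho=\theta/\kappa_b$ satisfies $\rho\le\varepsilon^2/2$ and $(\rho b^{r-1})^M\ge1/2$.
- Choose an integer $L$ with $\kappa_L\le2L^{r-1}$ and $\rho L^{r-1}\ge\max(r/(1-\theta),\varepsilon^{-2})$. Put $L_0=1$, $L_k=Lb^{k-1}$ for $1\le k\le M$, and $B_k=L_k^{r-1}$.
- Choose an integer $N\ge800B_M$. Put $\eta=\rho B_1/N$ and $n=\lfloor1/(400\eta)\rfloor$. Then $1/800\le n\eta\le1/400$.

Apply Lemma 5.2 with $N$ and $L_M$. By grouping the projections, we get decompositions $\mathcal P_{k,\sigma}$ of the identity into $L_k$ projections. For $1\le k<M$, each member of $\mathcal P_{k,\sigma}$ is the sum of $b$ members of $\mathcal P_{k+1,\sigma}$, called its children. Put $\mathcal P_{0,\sigma}=\{I\}$. By the triangle inequality in $L_2$, (5.1) holds at every level $k$. Define
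$$\|h\|_{k,\sigma}^p=B_k\sum_{P\in\mathcal P_{k,\sigma}}|Ph|^p\ \ge\ |h|^p.$$

**One factor.** Let $Z=\{0\}\cup(\{1,\dots,M\}\times\{1,\dots,N\})$, and read $(0,\sigma)$ as $0$. Put $\delta_k=\delta_0\rho^k$ for $k\le M$, with $\sum_{k=0}^M\delta_k=1$, and put $\delta_{M+1}=0$. Then $\delta_0\ge1/2$. Give the point $0$ mass $\delta_0$, and give $(k,\sigma)$ mass $\delta_k/N$ for $k\geq1$.

For $f:Z\to\mathbb R^d\otimes K$, let $\bar f_k=\mathbb E_\sigma f(k,\sigma)$ and define
$$U_0f(k,\sigma)=f(k-1,\sigma)\quad(k\ge1),\qquad U_0f(0)=\delta_0^{-1}\sum_{k=0}^M(\delta_k-\delta_{k+1})\bar f_k.$$
This operator preserves constants and means. If $\mathbb Ef=0$, then $|U_0f(0)|\le\rho\|f\|_2/\delta_0$, and so
$$\|U_0f\|_2^2\le(\rho+\rho^2/\delta_0)\|f\|_2^2\le\varepsilon^2\|f\|_2^2.\tag{5.3}$$

We claim that, for every $f$,
$$\mathbb E_z\|U_0f(z)\|_z^p\le(1+200\eta)\,\mathbb E_z\|f(z)\|_z^p.\tag{5.4}$$
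By convexity, the left side is at most $\sum_{k<M}\delta_kR_k+\delta_M|\bar f_M|^p$, where
$$R_k=(1-\rho)|\bar f_k|^p+\rho\,\mathbb E_\sigma\|f(k,\sigma)\|_{k+1,\sigma}^p.$$
Put $W_k=\mathbb E_\sigma\|f(k,\sigma)\|_{k,\sigma}^p\ge|\bar f_k|^p$. It suffices to prove $R_k\le(1+200\eta)W_k$. By continuity and homogeneity, we may assume $|\bar f_k|=1$.

For $k=0$, apply (5.2) with $m=1$ to $x=\sqrt L|Pf(0)|$, $P\in\mathcal P_{1,\sigma}$. The mean of $x$ is at most $1$. By (5.1), $R_0\le1+100\rho\kappa_L/N\le1+200\eta$.

For $k\ge1$, fix $\sigma$ and $P\in\mathcal P_{k,\sigma}$. Apply Lemma 5.3 on the children $P'$ of $P$, with
$$x(P')=\sqrt{L_{k+1}}\,|P'f(k,\sigma)|,\qquad y(P')=\sqrt{L_{k+1}}\,|P'\bar f_k|.$$
Now average over $P$ and $\sigma$. The average of $(\mathbb Ex^2)^r$ is $W_k$. The average of $xy$ is at least $\mathbb E_\sigma\langle f(k,\sigma),\bar f_k\rangle=1$. The average of $y$ is at most $1$, and that of $(y-1)^2$ is at most $100/N$. Hence $R_k\le W_k+100\eta$, which proves (5.4).

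**The tensor power.** Let $H=(\mathbb R^d)^{\otimes n}$. For $z\in Z^n$, let $\mathcal P_z$ consist of the projections $P_1\otimes\dots\otimes P_n$ with $P_i\in\mathcal P_{z_i}$. The base of our bundle is the set of pairs $(z,P)$, where $z$ has the product distribution and $P$ is uniform in $\mathcal P_z$. The fibre is the range of $P$.

Identify a function $f:Z^n\to H$ with the section $(z,P)\mapsto(\#\mathcal P_z)^{1/2}Pf(z)$. Then $\|f\|_2^2=\mathbb E_z|f(z)|^2$ and $\|f\|_p^p=\mathbb E_z\|f(z)\|_z^p$, where
$$\|h\|_z^p=(\#\mathcal P_z)^{r-1}\sum_{P\in\mathcal P_z}|Ph|^p.$$
Regard $H$ as the constant functions, so that $Q=\mathbb E_z$. Put $U=U_0^{\otimes n}$.

(i) For one factor, (5.1) gives $\|h\|_1\ge(1-50/N)|h|$ for all $h\in\mathbb R^d\otimes K$. Apply this in one factor at a time. For a unit vector $h\in H$ we get $\|h\|_1\ge1-50n/N$, so
$$\big\|\,|h(\cdot)|-1\big\|_2^2=2-2\|h\|_1\le100n/N\le\varepsilon^2.$$

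(ii) Since $U_0$ preserves constants and means, the first two assertions follow from (5.3). For the third, apply (5.4) in one coordinate at a time, with $z_i$ and $P_i$ fixed in the other coordinates. This gives $\|U\|_{p\to p}^p\le(1+200\eta)^n\le e^{1/2}$.

(iii) Write $(Sh)(z)=S_zh$ and $s(z)=\operatorname{tr}S_z/\dim H$. Then $\mathbb Es=1$. Given $\tau\in\{1,\dots,N\}^n$, take an orthonormal basis of $H$ adapted to the decomposition $\bigotimes_i\mathcal P_{M,\tau_i}$. For $z=((k_i,\sigma_i))_i$, let $J=\{i:k_i\ge1,\ \sigma_i=\tau_i\}$. Every basis vector $e$ satisfies
$$\|S_ze\|_z^p\ge|\langle S_ze,e\rangle|^p\prod_{i\in J}B_{k_i}.$$
Indeed, discarding the decompositions outside $J$ only decreases the norm, and $e$ lies in the range of one of the remaining projections.

Average over $e$, $z$ and $\tau$. We obtain
$$\|S\|^p\ge\mathbb E\big(|s|^pw\big),\qquad w(z)=\prod_i\Big(1+\frac{B_{k_i}-1}N\Big).$$
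By Hölder's inequality, $1\le\|S\|\,(\mathbb Ew^{1-q})^{1/q}$.

For $0\le t\le1$ we have $(1+t)^{1-q}\le1-ct$, where $c=1-2^{1-q}$. Also
$$\sum_{k=1}^M\delta_k\frac{B_k-1}N\ge\frac\eta4\sum_{k=1}^M(\rho b^{r-1})^{k-1}\ge\frac{M\eta}8.$$
So $\mathbb Ew^{1-q}\le e^{-cM/6400}$. This proves (iii) when $M$ is large. ∎

## 6. The space $Y$

Take $E_n,H_n,Q_n,U_n$ from Proposition 5.1 with $\varepsilon_n=2^{-n^2}$. The space $H_n$ always carries the norm $\|\cdot\|_2$. For $t\in\{p,q\}$ put
$$F_t=\Big(\sum(E_n,\|\cdot\|_t)\Big)_{\ell_t},\qquad G_t=\Big(\sum H_n\Big)_{\ell_t},\qquad\mathcal H=\Big(\sum H_n\Big)_{\ell_2}.$$
Then $F_t\simeq G_t\simeq\ell_t$. Maps on sequences act coordinatewise. Define
$$Y=\{x\in F_p:Qx\in\mathcal H\},\qquad\|x\|=\|x\|_{F_p}\vee\|Qx\|_{\mathcal H}.$$
The space $Y$ embeds in $\ell_p\oplus\ell_2$. Its dual is the sequence space $F_q+\mathcal H$, with the quotient norm from $F_q\oplus_1\mathcal H$.

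Let $R_\lambda$ denote the fibrewise radial projection onto the ball of radius $\lambda$. For $h\in H_n$ put $\tau h=R_{\|h\|_2}h$. By (i),
$$\|\tau h\|_\infty\le\|h\|_2,\qquad\|Q_n\tau h-h\|_2\le\|\tau h-h\|_2\le\varepsilon_n\|h\|_2.\tag{6.1}$$
By iteration, every vector has a preimage of at most twice its norm under $Q_n:(E_n,\|\cdot\|_p)\to H_n$. The same holds for $Q:Y\to\mathcal H$.

**Proposition 6.1.** *$Y$ is isomorphic to a complemented subspace of $L_p$.*

*Proof.* Let $\mathcal R$ be the space of sequences $x_n\in E_n$ with the norm (1.1). Rosenthal's argument [Ro] shows that $\mathcal R$ is complemented in $L_p$, as follows.

Represent $x\in E_n$ by the mean-zero variable $\langle x(\omega),g\rangle$, where $g$ is a standard Gaussian vector in the fibre. The orthogonal projection $\Pi_n$ onto these variables has norm at most $\gamma$ on $L_p$. Place the representations on independent factors. By Rosenthal's inequality their closed span is $\mathcal R$. Let $\mathbb E_n$ be the conditional expectation onto the $n$th factor. Interpolation between $2$ and $\infty$ gives $\sum\|\mathbb E_nf-\mathbb Ef\|_p^p\le2^p\|f\|_p^p$. Hence the orthogonal projection $\sum\Pi_n\mathbb E_n$ is bounded on $L_p$.

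Now define $A:Y\to\mathcal R\oplus F_p$ and $B:\mathcal R\oplus F_p\to Y$ by
$$Ax=(Ux,x),\qquad B(y,x)=y+x-Ux.$$
Both are bounded by (ii), because $\|U_nx_n\|_2\le\|Q_nx_n\|_2+\varepsilon_n\|x_n\|_p$ and $QB(y,x)=Qy$. Finally, $BA=I_Y$. ∎

**Proposition 6.2.** *$Y$ is not isomorphic to a complemented subspace of a finite sum of spaces $\ell_t$, $1<t<\infty$.*

*Proof.* Suppose it is. By Pitt's argument, all operators $\ell_t\to\mathcal H$ with $t>2$ are compact, and so are all operators $Y\to\ell_t$ with $t<2$. Hence there are $A:Y\to\ell_2$ and $B:\ell_2\to Y$ such that $Q-QBA$ is compact.

Similarly, $A$ is compact on $\ker Q=(\sum\ker Q_n)_{\ell_p}$, so $\|A|_{\ker Q_n}\|\to0$. By Maurey's theorem, these restrictions extend to operators $D_n:E_n\to\ell_2$ with $\|D_n\|\to0$. Then $A|_{E_n}-D_n=C_nQ_n$ for uniformly bounded operators $C_n:H_n\to\ell_2$.

Let $S_n:H_n\to E_n$ be the $n$th coordinate of $BC_n$. Compactness of $Q-QBA$ gives $\|Q_n-Q_nS_nQ_n\|_{p\to2}\to0$, and hence $\|I-Q_nS_n\|\to0$. For large $n$, the operators $S_n(Q_nS_n)^{-1}$ are thus uniformly bounded right inverses of $Q_n$. This contradicts (iii). ∎

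*Proof of Corollary C.* By quoted result 5, the last two propositions and duality, it suffices to show that $Y\not\simeq X_p$.

For $w=1,\frac12,\frac13,\dots$, let $V_w$ be $\ell_2$ with the norm $\|a\|_p\vee w\|a\|_2$. These spaces are uniformly complemented in $X_p$ [Ro]. So if $Y\simeq X_p$, there are $A:V_w\to Y$ and $B:Y\to V_w$ with $BA=I$ and norms bounded independently of $w$.

Averaging over signs gives $\sum_{i\le N}\|QAe_i\|^2\le\|A\|^2w^2N$ for large $N$. Since $Q$ is onto, infinitely many $Ae_i$ lie within $O(w)$ of $\ker Q$. But $B$ is compact on $\ker Q$. Hence $1\le\|e_i-e_j\|=O(w)$ for some $i\ne j$, which is false for small $w$. ∎

*Remark.* Alspach [Al, Remark 1.4] identified linear splitting as the missing step in classifying the complemented subspaces of $X_p$. Property (iii) shows that this step can fail. He also quotes a positive result of Alspach and Carothers for spaces with a "$p,2$ F.D.D." I have not seen their definition. By the results above, that conclusion cannot follow merely from having a norm of the form (1.1).

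## 7. Proof of Theorem B

Write $Y_p=Y$ and $Y_q=Y^*$. We show that *$Y_t\oplus\ell_t$ is uniformly homeomorphic to $\ell_t\oplus\ell_2$ for $t=p,q$.*

This implies Theorem B. Let $Z$ be the given sum, and let $t\ne2$ be one of its exponents. Then $Y_t\oplus Z$ is uniformly homeomorphic to $Z$. The two spaces are not isomorphic, by Proposition 6.2 applied to $Z$ or to $Z^*$.

**Step 1: almost linear maps on the blocks.** Put $\beta_n=3\varepsilon_n^{\min(2/p,\,(q-1)/2)}$. For $h,h'\in H_n$, (6.1) bounds $\tau h-\tau h'-\tau(h-h')$ in both $L_2$ and $L_\infty$. Interpolating,
$$\|\tau h-\tau h'\|_p\le\|h-h'\|_2+\beta_n(\|h\|_2+\|h'\|_2).\tag{7.1}$$

For $y\in E_n$ let $\tilde y=R_{\Lambda\|y\|_q}y$, where $\Lambda=\varepsilon_n^{-1/2}$, and put $\pi y=Q_n\tilde y$. Then
$$\|\tilde y\|_\infty\le\Lambda\|y\|_q,\qquad\|y-\tilde y\|_1\le\Lambda^{1-q}\|y\|_q.$$
Dualizing (6.1) gives $\|Q_nw\|_2\le\|w\|_1+\varepsilon_n\|w\|_2$. Apply this to $w=\tilde y-\tilde y'-v$ with $v\in H_n$:
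$$\|\pi y-\pi y'-v\|_2\le\|y-y'-v\|_q+\beta_n(\|y\|_q+\|y'\|_q+\|v\|_2).\tag{7.2}$$
On each single block, $\tau$ and $\pi$ are positively homogeneous and Lipschitz.

**Step 2: a coordinatewise bijection.** Call a positively homogeneous map $\phi$ *$m$-good* if it is uniformly continuous on bounded sets and
$$\|\phi x-\phi x'\|\le C\|x-x'\|+C4^{-m}(\|x\|+\|x'\|).$$
Here and below, $C$ denotes constants independent of $m$. A bijection is called $m$-good if it and its inverse are. Sums and compositions of $m$-good maps are $m$-good.

Since $\sum_{n>m}\beta_n\le C4^{-m}$, the estimates (6.1), (7.1) and (7.2) show that the following maps are $m$-good on the coordinates $n>m$:
$$\tau:G_p\to F_p,\qquad Q\tau-I:G_p\to\mathcal H,\qquad\Gamma:F_q\oplus\mathcal H\to G_q,$$
where $\Gamma(u,v)=\pi(u+v)-v$. Uniform continuity holds because these maps are Lipschitz on any finite set of coordinates, while the error on the remaining coordinates tends to $0$.

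For $t=p$, define $\Psi:Y\oplus G_p\to F_p\oplus\mathcal H$ by
$$\Psi(x,g)=\big(x+\tau g,\ Qx+(Q\tau-I)g\big).$$
Its inverse sends $(f,h)$ to $(f-\tau g,g)$, where $g=Qf-h$. Note that $Q(f-\tau g)=h-(Q\tau-I)g$.

For $t=q$, define $\Psi:Y^*\oplus G_q\to F_q\oplus\mathcal H$ by
$$\Psi(y,g)=(y-\pi y+g,\ \pi y-g).$$
Its inverse is $(u,v)\mapsto(u+v,\Gamma(u,v))$. The space $G_q$ is contractively contained in both $F_q$ and $\mathcal H$. If $y=u+v$, then $y-\pi y=u-\Gamma(u,v)$ and $\pi y=v+\Gamma(u,v)$. Any two points of $Y^*$ have such representatives with comparable norms and comparable distance.

In both cases we have a coordinatewise bijection $\Psi$ from $\mathcal X=Y_t\oplus G_t$ onto $\mathcal Z=F_t\oplus\mathcal H$. Its restriction $\Psi_{>m}$ to the coordinates $n>m$ is $m$-good.

**Step 3: gluing.** We follow the scheme of Ribe [Ri2], as developed in [JLS, K2].

Both $\mathcal X$ and $\mathcal Z$ are isomorphic to complemented subspaces of $L_t$. By quoted result 4, the spaces $\mathcal X_{\le m}\oplus\ell_t$ and $V_m=\mathcal Z_{\le m}\oplus\ell_t$ are uniformly isomorphic to $\ell_t$. Choose linear isomorphisms $J_m:\mathcal X_{\le m}\oplus\ell_t\to V_m$ with $\|J_m^{\pm1}\|\le C$. With $W=\ell_t$, the map
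$$\phi_m=J_m\oplus\Psi_{>m}\oplus I_W:\ \mathcal X\oplus\ell_t\oplus W\to\mathcal Z\oplus\ell_t\oplus W$$
is an $m$-good bijection. Moreover, $\phi_{m+1}\phi_m^{-1}$ is the direct sum of the identity on $\mathcal Z_{>m+1}\oplus W$ and an $m$-good bi-Lipschitz bijection $\alpha$ of $V=V_{m+1}$.

Identify $W$ with $\ell_t(V)$, with uniform constants, so that $V\oplus W=V\oplus V\oplus\cdots$. Let $O_\theta$ be the rotation of $V\oplus V$ by the angle $\theta$. The path
$$(\alpha\oplus I)\,O_\theta\,(\alpha^{-1}\oplus I)\,O_{-\theta},\qquad0\le\theta\le\pi/2,$$
joins $I$ to $\alpha\oplus\alpha^{-1}$. Run it on the pairs of coordinates $(1,2),(3,4),\dots$. Then run it backwards on the pairs $(3,2),(5,4),\dots$, keeping $\alpha$ in the first coordinate. This joins $I$ to $\alpha\oplus I\oplus I\oplus\cdots$. The $m$-good estimate passes to $\ell_t$-sums by Minkowski's inequality.

Composing with $\phi_m$, we obtain positively homogeneous bijections $\Phi_s$, $s\ge0$, with $\Phi_m=\phi_m$. For $s,s'\in[m,m+2]$ they satisfy
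$$\|\Phi_sx-\Phi_{s'}x'\|\le C\|x-x'\|+C\big(|s-s'|+4^{-m}\big)(\|x\|+\|x'\|),\tag{7.3}$$
and so do their inverses. The maps $(s,x)\mapsto\Phi_s^{\pm1}x$ are uniformly continuous on bounded sets.

Since $\|\Phi_sx\|\approx\|x\|$, these properties survive when $\Phi_sx$ is replaced by $\|x\|\Phi_sx/\|\Phi_sx\|$. So we may assume that each $\Phi_s$ preserves norms. Define
$$f(x)=\Phi_{\log(1+\|x\|)}(x).$$
This is a bijection, with inverse $y\mapsto\Phi^{-1}_{\log(1+\|y\|)}(y)$. It is uniformly continuous on bounded sets. For $\|x-x'\|\le1$, (7.3) gives
$$\|f(x)-f(x')\|\le C\|x-x'\|+C(1+\|x\|)^{1-\log4}.$$
The last term tends to $0$ as $\|x\|\to\infty$. Hence $f$ is uniformly continuous, and the same argument applies to $f^{-1}$. The domain of $f$ is isomorphic to $Y_t\oplus\ell_t$, and its range is isomorphic to $\ell_t\oplus\ell_2$. ∎
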